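# Sharp decay of the spectral gaps of the extended Harper model at every irrational frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_m$ be the spectral gap with label $m$ of the non-self-dual extended Harper model. Let $L$ be the Lyapunov exponent on the localized side, and $\beta$ the Liouville exponent of the frequency. We prove that $\limsup_{|m|\to\infty}|m|^{-1}\ln|G_m|=-\max\{L-2\beta,0\}$ for every irrational frequency. So the gaps decay exponentially if and only if $L>2\beta$. The same number is the exact rate of dynamical localization in expectation. For $\beta=0$ and nonsingular couplings, the gap exponent is a true limit.

## 1. Results

Write $e(x)=e^{2\pi ix}$ and $\|x\|=\operatorname{dist}(x,\mathbb Z)$. Fix an irrational $\alpha$ and couplings in region II:
$$\lambda_1,\lambda_3\ge0,\qquad \lambda_2>\Lambda:=\max\{1,\lambda_1+\lambda_3\}.$$
Put
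$$b(x)=\lambda_1e(-x)+\lambda_2+\lambda_3e(x),\qquad d(x)=\lambda_1e(-x)+1+\lambda_3e(x).$$
The extended Harper operator $H_x$ and its Aubry dual $\hat H_\theta$ are the self-adjoint tridiagonal matrices on $\ell^2(\mathbb Z)$ with
$$H_x(n,n)=2\cos2\pi(x+n\alpha),\qquad H_x(n,n+1)=b(x+(n+\tfrac12)\alpha),$$
$$\hat H_\theta(n,n)=2\lambda_2\cos2\pi(\theta+n\alpha),\qquad \hat H_\theta(n,n+1)=d(\theta+(n+\tfrac12)\alpha).$$
The case $\lambda_1=\lambda_3=0$ is the almost Mathieu operator (AMO). Since $\hat H/\lambda_2$ is the model in the dual region I, our results apply there too.

Both families have the same spectrum $\Sigma$, with extreme points $E_{\min},E_{\max}$, and the same integrated density of states $N$. Let $\varrho=1-N$, which is twice the rotation number. For $m\ne0$ define $G_m=(E_m^-,E_m^+)$, possibly empty, by
$$[E_m^-,E_m^+]=\{E:\varrho(E)=m\alpha-\lfloor m\alpha\rfloor\}.$$
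By Jensen's formula,
$$\mu:=e^{\int_0^1\ln|b|}=\tfrac12\Big(\lambda_2+\sqrt{\lambda_2^2-4\lambda_1\lambda_3}\Big),\qquad \hat\mu:=e^{\int_0^1\ln|d|}=\tfrac12\Big(\Lambda+\sqrt{\Lambda^2-4\lambda_1\lambda_3}\Big).$$
Set
$$L=\ln(\mu/\hat\mu)>0,\qquad \beta=\limsup_{k\to\infty}\frac{-\ln\|k\alpha\|}{k}\in[0,\infty].$$

### Previous results

* Shi and Yuan [SY] proved that there is a large absolute constant $C$ such that $L>C\beta$ implies $|G_m|\le e^{-L|m|/C}$ for large $|m|$. Liu and Shi [LS] proved an analogue for weakly coupled Schrödinger operators. To our knowledge these are the best exponential bounds for $\beta>0$.
* For the AMO with Diophantine $\alpha$ (that is, $\|k\alpha\|\ge c|k|^{-\tau}$), Leguil, You, Zhao and Zhou [LYZZ] obtained every rate below $L$. Ge, You and Zhou [GYZ, Theorem 1.1] then proved $|m|^{-1}\ln|G_m|\to-L$. In the same setting, Jitomirskaya, Krüger and Liu [JKL] found the exact rate of dynamical localization.
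* For the extended model with Diophantine $\alpha$, Xu and Zhao [XZ] proved exponential upper bounds. Han [H] studied openness of the gaps for $\beta=0$; see Remark 10.
* Avila, Last, Shamis and Zhou [ALSZ] showed that the AMO spectrum can be non-homogeneous for well-approximated $\alpha$.

### New results

**Theorem 1.** For every irrational $\alpha$ and every coupling in region II,
$$\limsup_{|m|\to\infty}\frac{\ln|G_m|}{|m|}=-\max\{L-2\beta,0\}.$$

Thus the hypothesis $L>C\beta$ of [SY] becomes $L>2\beta$, the rate $L/C$ becomes $L-2\beta$, and neither can be improved. For $\beta>0$ this is new even for the AMO.

**Theorem 2.** Let $\mathcal A(k)=\int_0^1\sup_{t\in\mathbb R}|e^{it\hat H_\theta}(0,k)|\,d\theta$. Under the same assumptions,
$$\limsup_{|k|\to\infty}\frac{\ln\mathcal A(k)}{|k|}=-\max\{L-2\beta,0\}.$$

**Theorem 3.** If $\beta=0$ and $d$ has no real zero, then $\lim_{|m|\to\infty}|m|^{-1}\ln|G_m|=-L$.

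Theorem 3 contains [GYZ, Theorem 1.1]. Its assumption on $d$ cannot simply be dropped (Remark 10). For $\beta>0$ we do not claim a lower bound for each individual gap.

### Method and credits

For the upper bound, we solve the equation $[\hat H,K]=0$ explicitly. Neither KAM theory nor multiscale analysis is used. Riedel [Ri] used difference equations of this kind for the AMO resolvent. Our solution uses the Askey–Wilson lowering and raising operators [AW], and is modelled on Rosengren's conjugation by $q$-exponentials in $U_q(\mathfrak{sl}_2)$ [Ro].

For optimality, we write the Weyl functions of $\hat H$ at symmetric phases as products over gaps. This refines the even/odd trace argument of Thouless [Th] and Avron–van Mouche–Simon [AMS].

The line $L=2\beta$ also occurs in a different problem, namely localization of the AMO at completely resonant phases [AJ, L1, L2]. We do not use those localization results.

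## 2. Preliminaries

Constants $c,C>0$ may depend on $\alpha$, the couplings and other fixed parameters. Put $\tau_M=\sum_{|m|>M}|G_m|$ and $B=\max_{E\in\Sigma}|E|+2$. A diagonal unitary conjugates $H_x$ to the real Jacobi matrix $J_x$ with off-diagonal entries $a_n=|H_x(n,n+1)|>0$. We use four known facts.

**(F1)** $N$ is continuous and $dN$ has support $\Sigma$. The bounded components of $\mathbb R\setminus\Sigma$ are the nonempty $G_m$. The sign changes of a nonzero real solution of $J_x\psi=E\psi$ have density $\varrho(E)$. See [DS, Te].

**(F2)** The Lyapunov exponent of $H$ vanishes on $\Sigma$ [JM]. By the Thouless formula, $\int\ln|E-y|\,dN(y)=\ln\mu$ for $E\in\Sigma$. Hence $dN$ is the equilibrium measure of $\Sigma$, and $\hat H$ has Lyapunov exponent $L$ on $\Sigma$. By Dini's theorem,
$$\int\ln\max\{|E-y|,r\}\,dN(y)\to\ln\mu\quad\text{as }r\to0,\text{ uniformly in }E\in\Sigma.\tag{2.1}$$

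**(F3)** Every $J_x$ is reflectionless on $\Sigma$. That is, put $\mathfrak m_+(z)=(J_x|_{[1,\infty)}-z)^{-1}(1,1)$ and $\mathfrak m_-(z)=(J_x|_{(-\infty,0]}-z)^{-1}(0,0)$. Then the boundary values satisfy $a_0^2\mathfrak m_+\overline{\mathfrak m_-}=1$ a.e. on $\Sigma$. In particular $(J_x-y-i0)^{-1}(0,0)$ is purely imaginary for a.e. $y\in\Sigma$. This follows from (F2), Kotani theory [Te, Ch. 5] and Remling's theorem on right limits [Re, Theorem 1.4], since the rotation is minimal.

**(F4)** For a trigonometric polynomial $g\not\equiv0$, unique ergodicity gives
$$\prod_{j=0}^{n-1}|g(x+j\alpha)|\le C_\epsilon\exp\Big(n\int_0^1\ln|g|+n\epsilon\Big)$$
uniformly in $x\in\mathbb R$. The matching lower bound holds if $|g|$ is replaced by any positive continuous function. If $q$ is a continued-fraction denominator of $\alpha$, then by [AJ, Lemma 9.7],
$$\prod_{0\le j<q}|2\sin\pi(x+j\alpha)|\ge q^{-C}\min_{0\le j<q}\|x+j\alpha\|.$$

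**Lemma 4 (duality).** For continuous $F$ put $A_p(x)=F(H_{x-p\alpha/2})(0,p)$ and $\hat A_l(\theta)=F(\hat H_{\theta-l\alpha/2})(0,l)$. Then
$$c_F(p,l):=\int_0^1A_p(x)e(-lx)\,dx=\int_0^1\hat A_l(\theta)e(-p\theta)\,d\theta.$$

*Proof.* Let $(W_{p,l}u)_n=e(l(x+(n+p/2)\alpha))u_{n+p}$. Then $W_{p,l}W_{p',l'}=e^{i\pi\alpha(pl'-lp')}W_{p+p',l+l'}$. So $W_{p,l}\mapsto W_{l,p}$ extends to a linear anti-automorphism. It sends $H$ to $\hat H$, hence $F(H)$ to $F(\hat H)$ for polynomial $F$. Compare coefficients, then approximate $F$ uniformly. ∎

**Lemma 5.** Let $E\in G_m$ and $l=-\lfloor m\alpha\rfloor$. There are nonzero real solutions $\psi_x$ of $J_x\psi=E\psi$, decaying at $+\infty$ and continuous in $x\in\mathbb R$, such that
$$\psi_x(0)-ia_0\psi_x(1)=e^{i\pi\varphi(x)},\qquad \varphi(x+1)=\varphi(x)+m,$$
$$\psi_{x+1}=(-1)^m\psi_x,\qquad \psi_x(n+1)=(-1)^lr(x)\psi_{x+\alpha}(n),$$
with $\varphi$ continuous and $r(x)>0$.

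*Proof.* The line of decaying solutions depends continuously on $x\in\mathbb R/\mathbb Z$. This gives $\psi_x$ and $\varphi$, with $\varphi(x+1)=\varphi(x)+m'$ for some integer $m'$.

Let $\Phi_x$ be the lift of the one-step map on the angle $\varphi$ with $\Phi_x(0)=\frac12$. Under this map, the integer nearest to the angle increases by one at each sign change and is otherwise unchanged. Invariance of the line gives $\Phi_x(\varphi(x))=\varphi(x+\alpha)+l'$ for an integer $l'$. By (F1), $m'\alpha+l'=\varrho(E)$. So $(m',l')=(m,l)$, and the stated relations follow. ∎

The solution $\psi_x^-(n)=\psi_{-x}(-n)$ of $J_x\psi=E\psi$ decays at $-\infty$. Since $E\notin\Sigma$, the Wronskian
$$W(x)=a_0\big(\psi_x^-(0)\psi_x(1)-\psi_x^-(1)\psi_x(0)\big)\tag{2.2}$$
never vanishes. So it has constant sign on $\mathbb R$.

## 3. Matrices commuting with the dual operator

Let $\mathcal Q(k)=\int_0^1\sup_F|F(\hat H_\theta)(0,k)|\,d\theta$, where the supremum is over Borel functions with $|F|\le1$. Clearly $\mathcal A\le\mathcal Q\le1$.

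**Proposition 6.** If $0<\kappa<L-2\beta$, then $\mathcal Q(k)\le Ce^{-\kappa|k|}$.

This section proves Proposition 6. Put
$$\omega=e^{i\pi\alpha},\qquad [k]=2\sin\pi k\alpha,\qquad [k]!=[1]\cdots[k],\qquad \mu'=\lambda_2-\mu.$$
Then $\mu\mu'=\lambda_1\lambda_3$ and $0\le\mu'<\mu$. We use the $q$-binomial theorem
$$\sum_{r=0}^n\frac{[n]!}{[r]!\,[n-r]!}z^r=\prod_{j=0}^{n-1}(1+\omega^{n-1-2j}z)\tag{3.1}$$
and the bounds
$$\Big|\frac{[n]!}{[r]!\,[n-r]!}\Big|\le C_\epsilon e^{\epsilon n},\qquad \frac1{|[n]!|}\le C_\epsilon e^{(\beta+\epsilon)n}.\tag{3.2}$$
The first bound follows from (3.1), (F4) and Cauchy's estimate. The second follows from the Hardy–Littlewood identity
$$\sum_{n\ge0}\frac{z^n}{\prod_{j=1}^n(1-\omega^{2j})}=\exp\sum_{n\ge1}\frac{z^n}{n(1-\omega^{2n})},$$
whose right side is analytic for $|z|<e^{-\beta}$. Both sides are the formal solution of $f(\omega^2z)=(1-z)f(z)$ with $f(0)=1$.

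Fix $\theta$ such that $\inf_l(1+l^2)\|2\theta+l\alpha\|>0$ and $d$ has no zero on $\theta+\frac\alpha2\mathbb Z$. Almost every $\theta$ qualifies. Let $K$ commute with $\hat H_\theta$, with $\|K\|\le1$.

### 3.1. The commutator equation

For $k\ge0$ and $\vartheta=\theta+(n+k/2)\alpha$, write
$$K(n,n+k)=\pi_k(\vartheta)h_k(\vartheta),\qquad \pi_k(\vartheta)=\prod_{j=0}^{k-1}d\big(\vartheta+(j-\tfrac{k-1}2)\alpha\big).$$
We say that $h_k$ has *level* $k$. The factor $\pi_k$ is the product of the hoppings over the $k$ bonds of the segment $[n,n+k]$.

Let $S(\vartheta)=2\sin2\pi\vartheta$ and $w(\vartheta)=d(\vartheta)d(-\vartheta)$. For $f$ of level $k$, define functions of levels $k+1$ and $k-1$ respectively by
$$\mathcal Df(\vartheta)=\frac{f(\vartheta-\frac\alpha2)-f(\vartheta+\frac\alpha2)}{S(\vartheta)},$$
$$\mathcal Rf(\vartheta)=\frac{w(\vartheta-\frac{k\alpha}2)f(\vartheta-\frac\alpha2)-w(\vartheta+\frac{k\alpha}2)f(\vartheta+\frac\alpha2)}{S(\vartheta)}.$$
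We have $\hat H_\theta(n,n)-\hat H_\theta(n+k,n+k)=\lambda_2[k]S(\vartheta)$. So the $(n,n+k)$ entry of $[\hat H_\theta,K]=0$, divided by $\pi_kS$, reads
$$\mathcal Dh_{k-1}=\lambda_2[k]h_k+\mathcal Rh_{k+1}\qquad(k\ge1).\tag{3.3}$$

On level $k\ge1$ we have
$$\mathcal D\mathcal R-\mathcal R\mathcal D=\mu\mu'[1][2k].\tag{3.4}$$
Indeed, the terms containing $f(\vartheta\pm\alpha)$ cancel, which leaves multiplication by $\mathcal D\mathcal R1$. Now $w=w_0+2w_1\cos2\pi\vartheta+2\mu\mu'\cos4\pi\vartheta$ for some constants $w_0,w_1$. Hence $\mathcal R1=w_1[k]+\mu\mu'[2k]\,2\cos2\pi\vartheta$. Finally $\mathcal D(2\cos2\pi\vartheta)=[1]$.

### 3.2. Bounds for products of $\mathcal D$ and $\mathcal R$

**Lemma 7.** Let $\mathcal W=\mathcal R^{n_1}\mathcal D^{n_2}\mathcal R^{n_3}$ map level $j$ to level $k$ through nonnegative levels, and let $n=n_1+n_2+n_3$. Then
$$|\pi_k(\vartheta)\,\mathcal Wh_j(\vartheta)|\le C_\epsilon\,\hat\mu^ne^{(\beta+\epsilon)n}\sum_{|l|\le n}\|2\vartheta+l\alpha\|^{-1},$$
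where $C_\epsilon$ does not depend on $\theta$, $K$, $\mathcal W$ or the levels.

*Proof.* For $0\le r\le n$ let $\vartheta_r=\vartheta+(r-n/2)\alpha$ and $X_r=2\cos2\pi\vartheta_r$. Then
$$\prod_{r'\ne r}(X_r-X_{r'})=\pm[r]!\,[n-r]!\;\Pi_r,\qquad \Pi_r(\vartheta):=\prod_{r'\ne r}2\sin\pi\big(2\vartheta+(r+r'-n)\alpha\big).$$
Write $\mathcal Wf(\vartheta)=\sum_rc_r(\vartheta)f(\vartheta_r)$, and put $\Gamma_r=\pi_k(\vartheta)c_r(\vartheta)/\pi_j(\vartheta_r)$. These are $1$-periodic meromorphic functions of $\vartheta$. Since $|\pi_jh_j|\le1$, it suffices to bound $\sum_r|\Gamma_r|$.

*(a) $\Pi_r\Gamma_r$ is entire.* Both $\mathcal D$ and $\mathcal R$ preserve even trigonometric polynomials, because their numerators are then odd. So $\sum_rc_rX_r^p$ is entire for every $p\ge0$. Combining these sums with the coefficients of the polynomial $\prod_{r'\ne r}(X-X_{r'})$ shows that $\Pi_rc_r$ is entire.

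The operators $\pi_{p+1}\mathcal D\pi_p^{-1}$ and $\pi_{p-1}\mathcal R\pi_p^{-1}$ have coefficients of the form $\pm d(\pm\vartheta+\text{const})/S(\vartheta)$. So $\Gamma_r$ is a polynomial in $(\lambda_1,\lambda_3)$ whose coefficients have only real poles. If $\lambda_1+\lambda_3<1$, then $\pi_j$ has no real zero, so $\Pi_r\Gamma_r$ is entire. By polynomial dependence, this holds for all couplings.

*(b) Bound on $|\operatorname{Im}\vartheta|=\eta$.* Take $\eta>0$ small in terms of $\epsilon$. We have $\int_0^1\ln|2\sin\pi(x\pm2i\eta)|\,dx=2\pi\eta$. So (F4) gives $c\le|\Pi_r|\le Ce^{\epsilon n}$ on these two lines.

With $X=2\cos2\pi\vartheta$, we have $\mathcal DX^p=[p]X^{p-1}+{}$lower terms. So $\mathcal D^n$ kills $1,\dots,X^{n-1}$ and sends $X^n$ to $[n]!$. By Lagrange interpolation, its coefficients are $[n]!/\prod_{r'\ne r}(X_r-X_{r'})$. By (3.2), these are at most $Ce^{\epsilon n}$ in modulus.

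Each step in the expansion of $\mathcal R^n$ adds one bond at an end of the segment, with weight $w$. So the coefficients of $\mathcal R^n$ are those of $\mathcal D^n$ times the product of $w$ over the $n$ added bonds.

Thus, for $\mathcal W=\mathcal D^n$ or $\mathcal R^n$, the function $\Gamma_r$ is a coefficient of $\mathcal D^n$ times $n$ values of $d(\pm\,\cdot)$. These values are taken along two runs of consecutive bonds. By (F4), $|\Gamma_r|\le C\hat\mu^ne^{2\epsilon n}$. Composing three such operators gives $|\Gamma_r|\le C\hat\mu^ne^{3\epsilon n}$ for general $\mathcal W$.

*(c) Real $\vartheta$.* By (a), (b) and the maximum principle, $|\Gamma_r|\le C\hat\mu^ne^{4\epsilon n}/|\Pi_r|$. Put $y=2\vartheta+(r-n)\alpha$. Partial fractions in the variable $e(y)$ give
$$\frac1{2|\Pi_r|}\le\prod_{l=0}^n\frac1{|2\sin\pi(y+l\alpha)|}\le\sum_{l=0}^n\frac1{|[l]!\,[n-l]!|\;|2\sin\pi(y+l\alpha)|}.$$
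Apply (3.2), sum over $r$, and rename $\epsilon$. ∎

### 3.3. Solving the equation

Define
$$a_{k,j}=\frac{(-\omega^{-k-1}/\mu)^j}{[j]!},\qquad \tilde a_{k,j}=\frac{(\omega^{-k-j}/\mu)^j}{[j]!},\qquad v_k=\sum_{j\ge0}a_{k,j}\mathcal R^jh_{k+j}.$$
All series below converge absolutely at each point. This follows from Lemma 7, (3.2), the choice of $\theta$, and $L>2\beta$.

Let $k\ge1$. From (3.4) and $[1]\sum_{p=k}^{k+j-1}[2p]=[j][2k+j-1]$ we get, on level $k+j-1$,
$$\mathcal D\mathcal R^j=\mathcal R^j\mathcal D+\mu\mu'[j][2k+j-1]\,\mathcal R^{j-1}.$$
Together with (3.3), this shows that the coefficient of $\mathcal R^jh_{k+j}$ in $\mathcal Dv_{k-1}$ is
$$\lambda_2[k+j]a_{k-1,j}+a_{k-1,j-1}+\mu\mu'[j+1][2k+j]a_{k-1,j+1},$$
where $a_{k-1,-1}=0$. This equals
$$a_{k-1,j}\Big(\mu\big([k+j]-\omega^k[j]\big)+\mu'\big([k+j]-\omega^{-k}[2k+j]\big)\Big).$$
The two inner brackets are $\omega^{-j}[k]$ and $-\omega^{-j-2k}[k]$. Also $\omega^{-j}a_{k-1,j}=a_{k,j}$. So the three-term recursion (3.3) becomes a two-term recursion:
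$$\mathcal Dv_{k-1}=\gamma_kv_k,\qquad \gamma_k=[k](\mu-\mu'\omega^{-2k}).$$

Next, for $n\ge1$, (3.1) gives
$$\sum_{r=0}^n\tilde a_{k,r}a_{k+r,n-r}=a_{k,n}\sum_{r=0}^n\frac{[n]!}{[r]!\,[n-r]!}(-\omega^{1-n})^r=0.$$
Hence $h_k=\sum_r\tilde a_{k,r}\mathcal R^rv_{k+r}$, and therefore
$$h_k=\sum_{r,j\ge0}\frac{\tilde a_{k,r}\,a_{0,j}}{\gamma_1\cdots\gamma_{k+r}}\;\mathcal R^r\mathcal D^{k+r}\mathcal R^jh_j.\tag{3.5}$$

The operator product in (3.5) has length $n=k+2r+j\ge k$. By (3.2) and (F4), its coefficient is at most $C\mu^{-n}e^{(\beta+\epsilon)n}$ in modulus. Fix $\kappa<\kappa'<L-2\beta$. Lemma 7 gives
$$|K(0,k)|\le C\sum_{n\ge k}\ \sum_{|l|\le n}\frac{e^{-\kappa'n}}{\|2\theta+(k+l)\alpha\|},$$
with $C$ independent of $\theta$ and $K$.

We also have $|K(0,k)|\le1$, and $\int_0^1\min\{1,t/\|y\|\}\,dy\le Ct\ln(2+1/t)$ for $t>0$. So
$$\mathcal Q(k)\le C\sum_{n\ge k}(n+1)^2e^{-\kappa'n}\le Ce^{-\kappa k}.$$
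Finally $\mathcal Q(-k)=\mathcal Q(k)$, by taking adjoints and shifting $\theta$. This proves Proposition 6. ∎

## 4. From localization to gaps

**Proposition 8.** For $|m|\ge3$ we have $|G_m|\le C\sum_{|k|\ge|m|-2}\mathcal A(k)$.

*Proof.* Let $\delta=|G_m|>0$, let $E$ be the midpoint of $G_m$, and put $\mathsf G=(H_x-E)^{-1}$. Fix a smooth $\chi$ with $\chi(y)=1/y$ for $|y|\ge\frac12$. Since $\chi\in H^1(\mathbb R)$, its Fourier transform is integrable. We have $\mathsf G=\delta^{-1}\chi((H_x-E)/\delta)$. By Lemma 4, the $k$-th Fourier coefficient in $x$ of any entry of $\mathsf G$ is at most $C\mathcal A(k)/\delta$ in modulus.

Let $\zeta^+=\psi_x(0)-ia_0\psi_x(1)$ and $\zeta^-=\psi_x^-(0)-ia_0\psi_x^-(1)$. Then $W=\operatorname{Im}(\zeta^-\overline{\zeta^+})\ne0$. For $n\le n'$ we have $(J_x-E)^{-1}(n,n')=\psi^-_x(n)\psi_x(n')/W$. Therefore
$$Z(x):=\frac{\zeta^-\zeta^+}{W}=\mathsf G(0,0)-a_0^2\,\mathsf G(1,1)-i\big(2H_x(1,0)\mathsf G(0,1)-1\big).$$
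Clearly $|Z|\ge1$. By Lemma 5, $\arg\zeta^+$ increases by $\pi m$ over a period. So does $\arg\zeta^-$, because $\zeta^-$ is never parallel to $\zeta^+$. Hence $Z$ has winding number $m$.

A nonvanishing trigonometric polynomial of degree less than $|m|$ cannot have winding number $m$. By Rouché's argument, $\sum_{|k|\ge|m|}|\hat Z(k)|\ge1$. Since $a_0^2$ and $H_x(1,0)$ are trigonometric polynomials of degree at most $2$, the claim follows. ∎

Propositions 6 and 8 give the inequalities "$\le$" in Theorems 1 and 2. For $L\le2\beta$ these inequalities are trivial.

## 5. A product formula

For $s,t\in\{0,1\}$ put $H^{st}=H_{(t-s\alpha)/2}$ and $\hat H^{st}=\hat H_{(t-s\alpha)/2}$. Let $A$ be one of these eight operators. Put $a=A(0,1)$ and $\mathfrak m(z)=(A|_{[1,\infty)}-z)^{-1}(1,1)$.

The operator $A$ commutes with the reflection $n\mapsto s-n$. Its even and odd parts $A^\pm$ are half-line tridiagonal matrices.

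* If $s=0$, then $A^-=A|_{[1,\infty)}$, and $A^+$ is $A|_{[0,\infty)}$ with $a$ replaced by $\sqrt2a$. Put
$$D=z-A(0,0)+2|a|^2\mathfrak m=-1/(A-z)^{-1}(0,0).$$
* If $s=1$, then $a$ is real, and $A^\pm$ is $A|_{[1,\infty)}$ with $\pm a$ added to its first diagonal entry. Put
$$D=(1+a\mathfrak m)/(1-a\mathfrak m).$$

Let $\nu^\pm$ be the spectral measure of $A^\pm$ at its first basis vector, and write $\mathcal C\nu(z)=\int d\nu(y)/(y-z)$. Then
$$\begin{aligned}s=0:&\quad D=z-A(0,0)+2|a|^2\mathcal C\nu^-,\qquad 1/D=-\mathcal C\nu^+;\\ s=1:&\quad D^{\pm1}=1\pm2a\,\mathcal C\nu^\mp.\end{aligned}\tag{5.1}$$
We write $D_{st}$ and $\hat D_{st}$ for the functions attached to $H^{st}$ and $\hat H^{st}$. Split the labels into four classes:
$$\mathcal M_{st}=\{m\ne0:\ m\equiv s,\ \lfloor m\alpha\rfloor\equiv t\pmod2\}.$$

**Proposition 9.** There are signs $\varepsilon_{st}=\pm1$ such that
$$\hat D_{st}(z)=\ell_{st}(z)\prod_{m\in\mathcal M_{st}}\Big(\frac{z-E_m^+}{z-E_m^-}\Big)^{\varepsilon_{st}},\tag{5.2}$$
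where $\ell_{00}=z-E_{\max}$, $\ell_{01}=z-E_{\min}$ and $\ell_{10}=\ell_{11}=1$.

*Proof. Step 1: a linear relation.* For a polynomial $F$ let $T(F)=\sum_nF(A)(n,s-n)$, which is a finite sum. For a large symmetric truncation of $A$, it equals $\operatorname{Tr}F(A^+)-\operatorname{Tr}F(A^-)$. For such a truncation we also have $D=\det(z-A^+)/\det(z-A^-)$. Removing the truncation gives, for large $z$,
$$\ln D(z)=(1-s)\ln z-\sum_{n\ge1}\frac{T(y^n)}{nz^n}.$$
By Lemma 4,
$$T_{st}(F)=\sum_{p\equiv s}\sum_l(-1)^{lt}c_F(p,l),\qquad \hat T_{st}(F)=\sum_{l\equiv s}\sum_p(-1)^{pt}c_F(p,l).$$
So $\hat T_{st}=\frac12\sum_{s',t'}(-1)^{st'+s't}T_{s't'}$. By analytic continuation,
$$\ln\hat D_{st}=\tfrac12\sum_{s',t'}(-1)^{st'+s't}\ln D_{s't'}\qquad(\operatorname{Im}z>0).\tag{5.3}$$

*Step 2: boundary values for $H$.* Let $\xi_{st}(y)=\frac1\pi\operatorname{Im}\ln D_{st}(y+i0)$. Since $b(t/2)>0$, (5.1) gives $\xi_{st}\in[0,1]$. It equals $0$ above $E_{\max}$ and $1-s$ below $E_{\min}$.

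By (F3), $\xi_{st}=\frac12$ a.e. on $\Sigma$. For $s=1$ this uses $\mathfrak m_+=\mathfrak m_-$, which gives $|a\mathfrak m|=1$.

Now let $E\in G_m$, $l=-\lfloor m\alpha\rfloor$, $x=(t-s\alpha)/2$ and $\psi=\psi_x$. Then $\mathfrak m=-\psi(1)/(a_0\psi(0))$, so
$$D_{0t}(E)=a_0\frac{\psi(-1)-\psi(1)}{\psi(0)},\qquad D_{1t}(E)=\frac{\psi(0)-\psi(1)}{\psi(0)+\psi(1)}.$$
Since $-x=x+s\alpha-t$, Lemma 5 shows that $\psi_{-x}$ is a positive multiple of $(-1)^{mt+ls}\psi(\cdot+s)$. By (2.2), $W(x)$ is a positive multiple of
$$(-1)^{mt+ls}\big(\psi(s)\psi(1)-\psi(s-1)\psi(0)\big).$$
Hence $D_{st}(E)$ has sign $\varsigma(-1)^{mt+ls}$, where $\varsigma=-\operatorname{sgn}W$ does not depend on $s,t$. That is, $\xi_{st}(E)=\frac12-\frac\varsigma2(-1)^{mt+ls}$.

*Step 3: boundary values for $\hat H$.* Insert these values in (5.3). The corresponding function $\hat\xi_{st}$ equals $\frac1\pi\arg\ell_{st}(y+i0)$ a.e., except on the gaps with $m\in\mathcal M_{st}$, where $-\varsigma$ is added.

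By (5.1), $\hat\xi_{st}$ takes all its values in $[0,1]$ or all in $[-1,0]$. So $-\varsigma$ is the same sign $\varepsilon_{st}$ on all these gaps.

The logarithms of the two sides of (5.2) thus have bounded imaginary parts with equal boundary values. Their difference vanishes at infinity, so they coincide. ∎

We record one more fact. Any subproduct $\Psi$ of the product in (5.2) has the form $\exp(\pm\int_U\frac{dy}{y-z})$, where $U$ is the union of the gaps involved. Its imaginary part has constant sign in the upper half-plane. Consequently
$$\Psi\text{ and }1/\Psi\text{ each have the form }1\pm\mathcal C\nu,\text{ with }\nu\ge0\text{ of total mass }|U|.\tag{5.4}$$

**Remark 10.** Expanding (5.2) at infinity gives $\sum_{m\in\mathcal M_{1t}}|G_m|=2|d(t/2)|$. Together with the cases $s=0$, it recovers Thouless's formula $|\Sigma|=4(\lambda_2-\Lambda)$.

If $\lambda_1+\lambda_3=1$, then $d(\frac12)=0$, so every gap with label in $\mathcal M_{11}$ is closed. These couplings must therefore be excluded from the all-gaps-open statement [H, Theorem 1.1]. For them $\hat H^{11}$ splits into two equal halves, so its eigenvalues are not simple. We do not use that theorem.

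## 6. The rate is optimal

**Lemma 11.** Let $I_0\subset I\subset[-B+1,B-1]$ be nondegenerate closed intervals with a common endpoint. Then
$$|I_0\cap\Sigma|\sqrt{|I|/|I_0|}\le C\,dN(I).$$

*Proof.* Write $\omega_Y$ for the equilibrium measure of a compact set $Y$. If $Y\subset Y'$, then $\omega_Y\ge\omega_{Y'}$ on $Y$ [Ra, §4.3]. Let $U=(u,u')$ be the interior of $I\setminus I_0$, and put
$$Y_1=\Sigma\cup([-B,B]\setminus I^\circ),\qquad Y_2=Y_1\setminus U,\qquad Y_3=[-B,B]\setminus U.$$
Then
$$dN(I)\ge\omega_{Y_1}(I)\ge\omega_{Y_2}(I)\ge\omega_{Y_3}(I_0\cap\Sigma).$$
The middle inequality follows by comparing the masses outside $I$.

If $U$ is empty, the density of $\omega_{Y_3}$ is bounded below and we are done. Otherwise the density is
$$\frac{|y-y_*|}{\pi\sqrt{(B^2-y^2)(y-u)(y-u')}},$$
where $y_*$ is the mean of $y$ on $U$ for the weight $|(B^2-y^2)(y-u)(y-u')|^{-1/2}$. Since $B^2-y^2$ is comparable to $1$ on $U$, the point $y_*$ is at distance at least $c|U|$ from both ends of $U$. So the density is at least $c\sqrt{|I|/|I_0|}$ on $I_0$. ∎

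**Proposition 12.** If $|G_m|\le Ce^{-\kappa|m|}$ for all $m$, with $\kappa>0$, then $\kappa+2\beta\le L$.

*Proof.* If $\beta=0$ let $\beta'=0$. Otherwise fix any $0<\beta'<\beta$. Let $p/q$ run through continued-fraction approximants of $\alpha$ with $q\to\infty$ and
$$|q\alpha-p|\le h:=e^{-\beta'q}.$$
Fix large integers $K,K'$, and put $M=Kq$ and $M'=K'M$. Constants may depend on $K$ and $K'$.

By Weyl's theorem for $m\alpha\bmod2$, each class has $n=M/2+o(M)$ labels with $|m|\le M$. The corresponding values of $\varrho$ equidistribute in $[0,1]$, so the points $E_m^\pm$ equidistribute with respect to $dN$.

*Step 1: choice of a class.* Let $d_j=\hat H^{st}(j,j+1)=d(\theta_j)$, where $\theta_j=\frac12(t+(2j+1-s)\alpha)$. We claim that for some $(s,t)$, depending on $q$,
$$|d_0\cdots d_n|^2\ge\hat\mu^Me^{-o(M)}.\tag{6.1}$$
If $d$ has no real zero, this is (F4). Otherwise its real zeros are $\pm\theta_*$. Then $|d|$ is a positive continuous function times at most two factors $|2\sin\pi(\theta\pm\theta_*)|$.

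Some class satisfies $\|\theta_j\pm\theta_*\|\ge1/(50M)$ for both signs and all $0\le j<M$. Suppose not. Then each of the four residue classes mod $2$ contains an integer vector $(k,k')$ with $|k|\le2M$ and $|2\theta_*-k\alpha-k'|<2/(50M)$. Taking differences gives two vectors, congruent to $(1,0)$ and $(0,1)$, with $|k|\le4M$ and $|k\alpha+k'|<4/(50M)$. Their determinant is odd and has modulus at most $32/50$, a contradiction.

For this class, (F4) on $K$ blocks of length $q$ gives $\prod_{0\le j<M}|d_j|\ge\hat\mu^Me^{-o(M)}$. The upper bound in (F4), applied to $n<j<M$, then gives (6.1).

*Step 2: a polynomial inequality.* Let $P$ be the monic polynomial of degree $n$ formed by the denominators in (5.2) with $|m|\le M$. Put
$$R(z)=\prod_{m\in\mathcal M_{st},\,|m|\le M}(z-E_m^-)(z-E_m^+).$$
Then $P^2\hat D_{st}=\ell_{st}R\,\Psi_1\Psi_2$. Here $\Psi_1$ contains the factors with $M<|m|\le M'$, and $\Psi_2$ those with $|m|>M'$.

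Take $A=\hat H^{st}$. Since $A^-$ is tridiagonal and $P$ is monic,
$$\int P^2d\nu^-=\|P(A^-)\delta_1\|^2\ge|d_1\cdots d_n|^2.$$
So (5.1) gives $\big|\oint_{|z|=B}P^2\hat D_{st}\,dz\big|\ge c|d_0\cdots d_n|^2$.

On the contour we have $|\Psi_1|\le C$, $|\Psi_2-1|\le C\tau_{M'}$ and $|R|\le(2B)^{2M}$. For large $K'$, replacing $\Psi_2$ by $1$ therefore causes an error that is negligible compared with (6.1). Applying (5.4) to the rational function $\Psi_1$, we get
$$\hat\mu^Me^{-o(M)}\le e^{-\kappa M}\max\big\{|R(E_m^\pm)|:\ m\in\mathcal M_{st},\ M<|m|\le M'\big\}.\tag{6.2}$$

By equidistribution and (2.1),
$$|R|\le\mu^Me^{o(M)}\quad\text{on }\Sigma.\tag{6.3}$$
This remains true, uniformly, after deleting any bounded number of factors of $R$, because the truncated logarithm in (2.1) is bounded. Now (6.2) and (6.3) give $\kappa\le L$, which settles the case $\beta=0$.

*Step 3: clustering when $\beta'>0$.* Fix an integer $K_0>3\beta'/\kappa$. Take $K>K_0+4$, and put $k=\lfloor(K-K_0)/2\rfloor$. Fix $m$ as in (6.2). Its *cluster* is the set of labels $m'\equiv m\pmod{2q}$ with $|m'|\le M'$. If $q\mid m$, we keep only those with $m'm>0$.

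We have $m'\alpha=m'p/q+m'(q\alpha-p)/q$, and the last term is $O(h)=o(1/q)$. So the cluster lies in $\mathcal M_{st}$. On the cluster, $\varrho(E^\pm_{m'})$ is an affine function of $m'$, with range of length $O(h)$.

Let $I_0$ be the convex hull of the points $E_{m'}^\pm$ with $m'$ in the cluster, $m'm>0$ and $|m'|\ge K_0q$. It contains $E_m^\pm$. Define $I$ as follows.

* If $q\nmid m$, let $I$ be the convex hull of the gap edges of the whole cluster.
* If $q\mid m$, then $\varrho$ is within $O(h)$ of $0$ or of $1$ on $I_0$. Let $I$ be the convex hull of $I_0$ and $E_{\max}+1$, respectively $E_{\min}-1$. Then $|I|\ge1$.

In both cases $I_0$ and $I$ share an endpoint, and $dN(I)\le Ch$.

On $I_0$ we have $\operatorname{dist}(\varrho,\mathbb Z/q)\ge K_0|q\alpha-p|$. So every gap in $I_0$ has label at least $K_0q$ in modulus. Hence $|I_0\setminus\Sigma|\le h^3$ for large $q$. If $|I_0|\ge2h^3$, Lemma 11 gives
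$$|I_0|\,|I|\le Ch^2.$$
If $|I_0|<2h^3$, this inequality is trivial.

At least $2k$ zeros of $R$, counted with multiplicity, lie in $I_0$. If $q\nmid m$, at least $2k$ further zeros lie in $I$; they come from labels of the opposite sign. If $q\mid m$, we use $|I|\ge1$ instead. Bounding the remaining factors by (6.3), we obtain
$$|R(E_m^\pm)|\le(|I_0|\,|I|)^{2k}\mu^Me^{o(M)}\le e^{-4\beta'kq}\mu^Me^{o(M)}.$$
Insert this in (6.2) and let $q\to\infty$. This gives $\kappa+4\beta'k/K\le L$. Now let $K\to\infty$ and then $\beta'\to\beta$. ∎

**Proof of Theorems 1 and 2.** The upper bounds were proved in Section 4. Suppose that one of the two limsups were smaller than $-\max\{L-2\beta,0\}$. Then $|G_m|\le Ce^{-\kappa|m|}$ for some $\kappa>\max\{L-2\beta,0\}$; for Theorem 2 this uses Proposition 8. That contradicts Proposition 12. ∎

## 7. Proof of Theorem 3

Assume that $\beta=0$ and that $d$ has no real zero. Put $\kappa=L/2$. By Theorem 1, $\tau_M\le e^{-\kappa M}$ for large $M$. Let
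$$\Delta(M)=\min_{0<j\le2M}\|j\alpha\|=e^{-o(M)}.$$
The numbers $0$, $1$ and $\varrho(E_m^-)$, for $0<|m|\le M$, are $\Delta(M)$-separated.

*Step 1: $N$ is Hölder continuous.* Let $\varpi(r)=\sup_{E\in\Sigma}dN([E-r,E+r])$. The boundary argument of $g(z)=(H_x-z)^{-1}(0,0)$ lies in $[0,\pi]$, and equals $\pi/2$ a.e. on $\Sigma$ by (F3). The exponential Herglotz representation therefore gives, for $E\in\Sigma$ and $0<r<1$,
$$\ln|g(E+ir)|\le C+\frac12\int_{[-B,B]\setminus\Sigma}\frac{|y-E|\,dy}{(y-E)^2+r^2}\le C+\ln\frac1r-\frac12\int_{\Sigma\cap\{|y-E|>r\}}\frac{dy}{|y-E|}.$$
Also $dN([E-r,E+r])\le2r\sup_x|g(E+ir)|$.

Suppose that $M$ is large and
$$\varpi(e^{-\kappa M/2})<\Delta(M).\tag{7.1}$$
Then on one side of each $E\in\Sigma$, the adjacent interval of length $e^{-\kappa M/2}$ lies in $\Sigma$ up to measure $\tau_M$. For $r=e^{-\kappa M}$, the last integral is thus at least $\kappa M/2-1$. Hence
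$$\varpi(e^{-\kappa M})\le Ce^{-\kappa M/4}<\Delta(2M),$$
which is (7.1) for $2M$.

To start the induction, note that (2.1) implies $\varpi(r)\ln(1/r)\to0$. Take $M=\lfloor(q-1)/2\rfloor$, with $q$ a large continued-fraction denominator. Then $\Delta(M)\ge1/(2q)$, so (7.1) holds. We conclude that $\varpi(r)\le Cr^{1/8}$.

*Step 2: a well-placed eigenvector.* Fix a small $\epsilon>0$. Let $m\in\mathcal M_{st}$ with $|m|$ large, and put $\sigma=e^{-\epsilon|m|}$. From now on $C$ does not depend on $\epsilon$ or $m$.

By Proposition 6 and the RAGE theorem, $\hat H_\theta$ has pure point spectrum for a.e. $\theta$. The eigenvalues are simple because $d\ne0$. Summing over normalized eigenvectors $u$, Proposition 6 gives
$$\int_0^1\sum_u|u_0|\sum_ke^{\kappa|k|}|u_k|\,d\theta\le C.$$
On the other hand, restrict to eigenvalues $E$ with $|\varrho(E)-\varrho(E_m^-)|\le\sigma$. By the definition of $N$, the restricted sum satisfies $\int_0^1\sum_u|u_0|^2\,d\theta\ge\sigma$. So there are such an $E$, a phase with $2\theta\notin\mathbb Z+\alpha\mathbb Z$, and a rescaled eigenvector $u$ with
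$$\hat H_\theta u=Eu,\qquad u_0=1,\qquad \sum_ke^{\kappa|k|}|u_k|\le C/\sigma.\tag{7.2}$$

Let $f(x)=\sum_k\overline{u_k}\,e(kx)$. Then $n\mapsto e(n\theta)f(x+n\alpha)$ solves $H_x\psi=E\psi$. Put
$$\Xi(x)=b(x+\tfrac\alpha2)\,e(\theta)f(x+\alpha)\overline{f(x)}.$$
The current $\operatorname{Im}\Xi$ is invariant under $x\mapsto x+\alpha$, hence constant.

This constant is not zero. Indeed, $\phi=f/\bar f$ extends continuously to the circle, because $f$ is analytic. If $\Xi$ were real, then $e(2\theta)(b/\bar b)(x+\frac\alpha2)\,\phi(x+\alpha)=\phi(x)$. Integrating arguments and using $\int_0^1\arg b=0$ would give $2\theta\in\mathbb Z+\alpha\mathbb Z$.

So $f$ has no real zero. Let $k_0$ be its winding number. The principal argument of $\Xi$ has constant sign and is the phase increment of the corresponding solution for $J_x$. Its mean is $2\pi(\theta+k_0\alpha)$ modulo $2\pi$. Counting sign changes of the real part of that solution, (F1) gives
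$$\theta+k_0\alpha\equiv\pm\varrho(E)/2\pmod1.$$
Replacing $(\theta,u_k)$ by $(-\theta,u_{-k})$ if necessary, we may take the plus sign.

We claim that $|k_0|\le C\epsilon|m|$. By (7.2), $V=\ln(C/(\sigma|f|))$ is nonnegative and superharmonic on $|\operatorname{Im}x|<y_0:=\kappa/2\pi$. Since $f$ has mean $1$, we have $V\le C\epsilon|m|$ at some real point. Let $\bar V(y)$ be the mean of $V$ on $\operatorname{Im}x=y$. Poisson's inequality in the strip $|\operatorname{Im}x|<y_0/2$ gives $\bar V(y_0/2)\le C\epsilon|m|$. As $\bar V$ is concave and nonnegative, $2\pi|k_0|=|\bar V'(0)|\le C\epsilon|m|$.

*Step 3: spectral mass at the symmetric phase.* With $n_0=(m+s)/2-k_0$, we have
$$\theta\equiv\tfrac12(t-s\alpha)+n_0\alpha+O(\sigma)\pmod 1.$$
So $\tilde u=u(\cdot-n_0)$ satisfies $\|(\hat H^{st}-E)\tilde u\|\le C_1\sigma\|\tilde u\|$. Let $I=[E-2C_1\sigma,E+2C_1\sigma]$, and let $P_I$ be the spectral projection of $\hat H^{st}$. Then $\|P_I\tilde u\|\ge\frac12\|\tilde u\|$. By (7.2),
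$$\sum_{|n|\le(1/2+C\epsilon)|m|}\|P_I\delta_n\|\ge\tfrac14.$$

The even and odd parts of $\delta_n$ are obtained from the first basis vectors by applying the orthonormal polynomials of $\nu^\pm$. On $\Sigma$ these polynomials are at most $C_\epsilon e^{(L+\epsilon)|n|}$ in modulus. This follows from (F2), the uniform upper bound for continuous cocycles over an irrational rotation [F], and compactness of $\Sigma$. Hence
$$\nu^+(I)+\nu^-(I)\ge e^{-(L+C\epsilon)|m|}.\tag{7.3}$$

*Step 4: this mass comes from $G_m$.* Write $\hat D_{st}=\Phi\Psi$. Here $\Phi$ consists of $\ell_{st}$ and the factors of (5.2) with labels $m'\ne m$, $|m'|\le3|m|$.

By Step 1, on the $\sigma$-neighbourhood of $I$ we have
$$|\varrho-\varrho(E_m^-)|\le C\sigma^{1/8}<\Delta(3|m|).$$
So $I$ is at distance at least $\sigma$ from $E_{\min}$, from $E_{\max}$, and from the gaps occurring in $\Phi$. Those gaps are disjoint, so their factors contribute at most $\int_{\sigma<|y|<2B}dy/|y|$ to $\big|\ln|\Phi|\big|$ on $I$. Thus $\Phi$ is real-analytic near $I$, with $|\Phi|^{\pm1}\le C\sigma^{-3}$ on $I$.

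By (5.1), (5.4) and Stieltjes inversion,
$$\nu^\pm(I)\le C\sigma^{-3}\big(|G_m|+\tau_{3|m|}\big).$$
Since $\tau_{3|m|}\le e^{-3L|m|/2}$, (7.3) gives $|G_m|\ge e^{-(L+C\epsilon)|m|}$ for small $\epsilon$ and large $|m|$. Together with Theorem 1, this proves Theorem 3. ∎
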